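\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amsfonts,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\title{Sharp isoperimetric inequality and noncollapsing for ancient Ricci flows with finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Y. Zhang proved that finite asymptotic entropy forces certain ancient Ricci flows to be noncollapsed. We strengthen this to an isoperimetric inequality with the best constant, valid on every time slice and with no sign condition on the curvature. Equality characterizes balls in the Gaussian shrinker. We also prove the sharp $L^p$ logarithmic Sobolev and Sobolev inequalities for $1\le p\le2$. The proofs rest on a family of monotone entropies for the Ricci flow, of which Perelman's is the quadratic member.

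\tableofcontents

\section{Introduction}

Throughout, $(M^n,g(t))$, $n\ge2$, is a complete connected solution of $\partial_tg=-2Ric$ whose curvature is bounded on each compact time interval. If the solution is ancient, then Perelman's entropy \cite{Per} of a conjugate heat kernel has a limit $\bar W\in[-\infty,0]$ as time goes to $-\infty$. This limit, the \textit{asymptotic entropy}, does not depend on the base point; see section 2.

Y. Zhang \cite{Zhang} proved two main theorems about $\bar W$. One is a gap theorem at $\bar W=0$. The other, \cite[Theorem 1.2]{Zhang}, is the subject of this paper. It says that $\bar W\ge-\beta$ implies $\kappa(n,\beta)$-noncollapsing on all scales, provided that the curvature operator is nonnegative and the last time slice has bounded geometry. The constant comes from a compactness argument. The extra hypotheses were removed, and $\kappa$ was improved to $c(n)e^{\bar W}$, through the estimates of Bamler \cite{Bam} and Ma--Zhang \cite{MZ}. Using Bamler's structure theory, Chan--Ma--Zhang \cite{CMZ} then showed that $\inf_t\nu(g(t))=\bar W$. This is a sharp $L^2$ logarithmic Sobolev inequality, and they deduced an $L^2$ Sobolev inequality with an unspecified dimensional constant.

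All these statements lie at or below the $L^2$ level, while the strongest form of noncollapsing is an isoperimetric inequality. For static Ricci-flat solutions, $e^{\bar W}$ is the asymptotic volume ratio by Ni \cite{Ni}, and the sharp isoperimetric inequality is due to Brendle \cite{Br} (see \cite{AFM} for dimension three). Along nonstatic flows, uniform Sobolev inequalities with exponent greater than one go back to \cite{QZ,Ye,Hsu}. Isoperimetric estimates were obtained by Hamilton \cite{Ham} on the two-sphere and by Tian--Zhang \cite{TZ} for the Fano K\"ahler--Ricci flow. Recently Koirala \cite{Ko} proved the Gaussian isoperimetric inequality for conjugate heat kernel measures. Our main result concerns the Riemannian measure. We write $\omega_n$ for the volume of the Euclidean unit ball, and recall that ancient solutions have scalar curvature $R\ge0$ \cite{Chen}.

\begin{theorem}\label{thm:iso}
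Let $(M^n,g(t))_{t\in(-\infty,0]}$ be an ancient solution with $\bar W>-\infty$. On any time slice, every nonempty bounded open set $\Omega$ with smooth (possibly empty) boundary satisfies
\begin{equation}\label{eq:iso}
\Area(\partial\Omega)+\int_\Omega\sqrt R\,dg\ \ge\ n\big(\omega_ne^{\bar W}\big)^{\frac1n}\Vol(\Omega)^{\frac{n-1}n}.
\end{equation}
Equality holds if and only if the flow is the static Euclidean space, that is, the Gaussian shrinker, and $\Omega$ is a ball.
\end{theorem}

Here $\sqrt R$ plays the part of the mean curvature in the Michael--Simon inequality \cite{MS}. Some such term is necessary, since $M$ may be closed and $\Omega=M$. On every Ricci-flat manifold of Euclidean volume growth, large balls show that the constant on the right cannot be increased. Theorem \ref{thm:iso} makes the constant in Zhang's theorem explicit. It also gives a version, free of curvature sign conditions, of Perelman's assertion that bounded entropy is equivalent to noncollapsing.

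\begin{corollary}\label{cor:vol}
Let $(M^n,g(t))_{t\in(-\infty,0]}$ be an ancient solution.
\begin{enumerate}[(a)]
\item If $R(\cdot,t)\le A$ on the ball $B_t(x,r)$, then
\[
\Vol(B_t(x,r))\ge e^{\bar W-\frac12r\sqrt A}\,\omega_nr^n.
\]
In particular, $\bar W\ge-\beta$ implies $\kappa$-noncollapsing on all scales with $\kappa=\omega_ne^{-\beta-1/2}$.
\item $\bar W>-\infty$ if and only if there is $c>0$ such that the left side of \eqref{eq:iso} is at least $c\Vol(\Omega)^{\frac{n-1}n}$ for all $\Omega$ and all times.
\end{enumerate}
\end{corollary}

The next theorem joins \eqref{eq:iso} to Perelman's logarithmic Sobolev inequality. For $\frac1p+\frac1q=1$, and with $0^0=1$, put
\begin{align*}
L_{n,p}&=\frac pn\Big(\frac{p-1}e\Big)^{p-1}\big(\omega_n\Gamma(1+\tfrac nq)\big)^{-\frac pn},\\
S_{n,p}&=n\Big(\frac{n-p}{p-1}\Big)^{p-1}\bigg(\frac{\omega_n\Gamma(1+\frac nq)\Gamma(\frac np)}{\Gamma(n)}\bigg)^{\frac pn}\quad(1<p<n),\qquad S_{n,1}=n\omega_n^{1/n}.
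\end{align*}
These are the best constants on $\mathbb R^n$ in the inequalities below; see \cite{DD,Gen} and \cite{Au,Ta}.

\begin{theorem}\label{thm:Lp}
Let $(M^n,g(t))_{t\in(-\infty,0]}$ be an ancient solution with $\bar W>-\infty$, and let $1\le p\le2$. The following hold on each time slice, for all $u\in C_0^\infty(M)$.
\begin{enumerate}[(a)]
\item If $\int_M|u|^pdg=1$, then
\begin{equation}\label{eq:lsi}
\int_M|u|^p\log|u|^p\,dg\le\frac np\log\bigg(L_{n,p}\int_M\Big(|\nabla u|^2+\frac R{p^2}u^2\Big)^{\frac p2}dg\bigg)-\bar W.
\end{equation}
\item If $p<n$ and $p^*=\frac{np}{n-p}$, then
\begin{equation}\label{eq:sob}
\int_M\Big(|\nabla u|^p+\frac{R^{p/2}}{p^p}|u|^p\Big)dg\ge e^{\frac pn\bar W}S_{n,p}\,\|u\|_{p^*}^p.
\end{equation}
\end{enumerate}
For every $p>2$, inequality \eqref{eq:lsi} fails on the shrinking sphere.
\end{theorem}

The case $p=2$ of (a) is the result of \cite{CMZ} quoted above. For Ricci-flat manifolds, (a) and (b) are contained in \cite{BKT,BK,Br}, where the constants are shown to be optimal.

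Our method also works on a finite time interval. There it needs only the pointed Nash entropy $\N$ at points of $\Omega$.

\begin{theorem}\label{thm:local}
Let $(M^n,g(t))_{t\in[-T,0]}$ be a Ricci flow with $R\ge-K$, where $K\ge0$. Let $\Omega$ be a bounded open set with smooth boundary such that $\N_{(x,0)}(T)\ge-\beta$ for all $x\in\Omega$. Then, with respect to $g(0)$,
\begin{equation}\label{eq:local}
\Area(\partial\Omega)+\int_\Omega\Big(\sqrt{R+K}+\sqrt{n/T}\Big)dg\ \ge\ n\big(\omega_ne^{-\beta}\big)^{\frac1n}\Vol(\Omega)^{\frac{n-1}n}.
\end{equation}
\end{theorem}

On a closed manifold one may take $-\beta=\mu(g(-T),T)$. Thus \eqref{eq:local} holds uniformly up to any finite singular time.

The idea of the proofs is as follows. The integrand of Perelman's entropy contains $\tau v^2$, where $v=\sqrt{|\nabla f|^2+R}$, and $\tau v^2$ is the Legendre transform of the Gaussian exponent $|y|^2/4\tau$. We replace the Gaussian by another radial solution of the Euclidean heat equation. For Theorem \ref{thm:iso} it is the solution issuing from the indicator function of a ball. The resulting entropy is still monotone (Proposition \ref{prop:mono}). At $\tau=0$ it measures the perimeter, and for large $\tau$ it is bounded below by Perelman's entropy up to a vanishing error. The Legendre transform formulation of Euclidean logarithmic Sobolev inequalities comes from Gentil \cite{Gen}, and the device of running the heat flow on all entries of an inequality is familiar from Barthe--Cordero-Erausquin \cite{BC}.

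We do not improve the constant in the gap theorem of \cite{Zhang}. We also leave open whether, for $p<2$, the integrand in \eqref{eq:sob} can be replaced by the smaller one in \eqref{eq:lsi}.

Section 2 recalls the pointed entropies and introduces a class of solutions for which integration by parts is harmless. Section 3 contains the monotonicity formula. In section 4 we compare the new entropies with the Nash entropy, and in section 5 we prove the results above.

\section{Preliminaries}

Let $H_{(z,s)}(x,t)$, $s<t$, be the minimal heat kernel of the flow. Fix $(x,t)$ and $\tau>0$. Then $H=H_{(\cdot,t-\tau)}(x,t)$ is a probability density on $(M,g(t-\tau))$, and the pointed Nash entropy and pointed entropy are
\begin{align*}
\N_{(x,t)}(\tau)&=-\int_MH\log H\,dg-\frac n2\log(4\pi\tau)-\frac n2,\\
\W_{(x,t)}(\tau)&=\N_{(x,t)}(\tau)+\tau\int_M\big(|\nabla\log H|^2+R\big)H\,dg-\frac n2.
\end{align*}
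We use the following known facts.

\begin{lemma}\label{lem:facts}
\begin{enumerate}[(1)]
\item $\N_{(x,t)}(\tau)$ is the average of $\W_{(x,t)}$ over $(0,\tau)$. Both are nonincreasing in $\tau$, and $\W_{(x,t)}\le\N_{(x,t)}\le0$.
\item On an ancient solution, both converge as $\tau\to\infty$ to a number $\bar W\in[-\infty,0]$ independent of $(x,t)$. In particular $\N_{(x,t)}(\tau)\ge\bar W$ always.
\end{enumerate}
\end{lemma}

For (1) see \cite{Per,HN,MZ}. Item (2) is proved in \cite[Section 4]{MZ}, following \cite[Section 4]{Zhang} and \cite[Corollary 5.11]{Bam}.

From now on the slice under study is $t=0$, and $\tau=-t\in[0,T]$. Until Proposition \ref{prop:compact} we assume that all covariant derivatives of the curvature are bounded for $\tau\in[0,T]$. By Shi's estimates this is automatic for ancient solutions, and in general it holds after decreasing $T$ slightly.

Call a smooth probability density $\rho_0=e^{-f_0}$ on $(M,g(0))$ \textit{tame} if $\nabla^jf_0$ is bounded for each $j\ge1$ and $\int|f_0|\rho_0\,dg<\infty$. Its evolution under the conjugate heat equation $\partial_\tau\rho=\Delta\rho-R\rho$ is
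\begin{equation}\label{eq:rep}
\rho(z,\tau)=e^{-f(z,\tau)}=\int_MH_{(z,-\tau)}(x,0)\rho_0(x)\,dg_0(x).
\end{equation}
Note that no factor $(4\pi\tau)^{-n/2}$ is split off from $e^{-f}$.

\begin{lemma}\label{lem:tame}
There exists a tame density $\rho_*$. If $\rho_0$ is tame, then $f-f_0$ and each $\nabla^jf$, $j\ge1$, are bounded on $M\times[0,T]$.
\end{lemma}

\begin{proof}
Local parabolic estimates are applied after pulling back by the exponential maps of $g(0)$, so no injectivity radius bound is needed. Run the heat equation of the fixed metric $g(0)$ for unit time, starting from a distance function $d(o,\cdot)$. The result $\psi$ differs from $d(o,\cdot)$ by a bounded amount and has bounded derivatives of every positive order. Volume grows at most exponentially, so $\rho_*=ce^{-C\psi}$ is tame for large $C$ and suitable $c$.

Now let $\rho_0$ be tame. The problem
\[
\partial_\tau w=\Delta w-2\langle\nabla f_0,\nabla w\rangle+\big(|\nabla f_0|^2-\Delta f_0-R\big)w,\qquad w(\cdot,0)=1,
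\]
has coefficients that are bounded with all derivatives. It therefore has a solution with $e^{-C\tau}\le w\le e^{C\tau}$, whose derivatives are bounded by the Schauder estimates. The function $w\rho_0$ solves the conjugate heat equation, and integration against cutoffs shows that it has mass one. By minimality of $H$ it dominates \eqref{eq:rep}, which also has mass one. Hence $\rho=w\rho_0$.
\end{proof}

Write $\dv_f=\dv-\langle\nabla f,\cdot\,\rangle$, $\Delta_f=\dv_f\nabla$, and
\[
D=\partial_\tau+\langle\nabla f,\nabla\,\cdot\,\rangle,\qquad P=Ric+\nabla^2f,\qquad Q=|\nabla f|^2+R.
\]
For tame data we have $\rho\,dg\le C\rho_0\,dg_0$. In the computations below, each integrand is $\rho$ times a quantity bounded by $C(1+|f_0|)$, locally uniformly in $\tau>0$. We may therefore differentiate under the integral sign and, using Lipschitz cutoffs, integrate by parts. In particular $\frac d{d\tau}\int F\rho\,dg=\int(DF)\rho\,dg$ for the functions $F$ that occur. Since $\partial_\tau f=\Delta f-|\nabla f|^2+R$, we have $Df=\tr P$, and so
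\begin{equation}\label{eq:shannon}
\frac d{d\tau}\int_Mf\rho\,dg=\int_M(\tr P)\rho\,dg=\int_MQ\rho\,dg.
\end{equation}
The next identity is a pointwise form of Perelman's formula for the $\mathcal F$-functional.

\begin{lemma}\label{lem:DQ}
$DQ=-2|P|^2-\Delta_fQ+4\dv_f(P\nabla f)$.
\end{lemma}

\begin{proof}
The equation $\partial_\tau R=-\Delta R-2|Ric|^2$, Bochner's formula and the contracted Bianchi identity give, respectively,
\begin{align*}
DQ&=-\Delta R-2|Ric|^2+3\langle\nabla R,\nabla f\rangle+2\langle\nabla\Delta f,\nabla f\rangle-2P(\nabla f,\nabla f),\\
\Delta_fQ&=\Delta R+2|\nabla^2f|^2-\langle\nabla R,\nabla f\rangle+2\langle\nabla\Delta f,\nabla f\rangle+2(Ric-\nabla^2f)(\nabla f,\nabla f),\\
\dv_f(P\nabla f)&=\langle P,\nabla^2f\rangle+\tfrac12\langle\nabla R,\nabla f\rangle+\langle\nabla\Delta f,\nabla f\rangle-\nabla^2f(\nabla f,\nabla f).
\end{align*}
The sum of the first two lines minus four times the third is $-2|Ric|^2+2|\nabla^2f|^2-4\langle P,\nabla^2f\rangle$, which equals $-2|P|^2$.
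\end{proof}

\section{A family of monotone entropies}

Fix $r>0$ and $p\in[1,2]$, and let $q\in[2,\infty]$ be the conjugate exponent. Define a radial probability density on $\mathbb R^n$ by
\[
h_0(y)=\frac{e^{-|y/r|^q/q}}{Z_qr^n},\qquad Z_q=\omega_nq^{n/q}\Gamma(1+\tfrac nq).
\]
For $q=\infty$ this means that $Z_\infty=\omega_n$ and $h_0$ is uniform on the ball of radius $r$. Let $h(y,\tau)=e^{-\phi(|y|,\tau)}$ be the convolution of $h_0$ with the Euclidean heat kernel. Primes on $\phi$ denote derivatives in $\sigma=|y|$.

\begin{lemma}\label{lem:model}
For each $\tau>0$ there is $c(\tau)>0$ such that, for all $\sigma>0$,
\[
c(\tau)\le\frac{\phi'}\sigma\le\frac1{2\tau},\qquad\phi''\ge\frac{\phi'}\sigma.
\]
The last inequality is strict if $q=\infty$.
\end{lemma}

\begin{proof}
Put $\lambda=\sigma^2/4\tau$, and regard $h_0$ as a function of the radius. Expanding the spherical mean of the heat kernel in a power series gives
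\[
h=e^{-\lambda}\sum_{j\ge0}c_j\frac{\lambda^j}{j!},\qquad c_j=\frac1{\Gamma(\alpha)}\int_0^\infty s^{\alpha-1}\eta(s)\,ds,
\]
where $\alpha=j+\frac n2$ and $\eta(s)=e^{-s}h_0(2\sqrt{\tau s})$. (This is the usual Poisson expansion of the noncentral chi-square law.) For some $B>0$, the function $\eta$ is a constant multiple of $e^{-s-Bs^{q/2}}$ if $q<\infty$, and of $e^{-s}1_{\{s<B\}}$ if $q=\infty$. Integration by parts gives, in the two cases,
\[
\frac{c_j}{c_{j+1}}=1+\frac{Bq}2\,\frac{\int_0^\infty s^{\alpha+\frac q2-1}\eta\,ds}{\int_0^\infty s^\alpha\eta\,ds},\qquad
\frac{c_j}{c_{j+1}}=1+\frac{e^{-B}}{\int_0^B(s/B)^\alpha e^{-s}ds}.
\]
The first expression is nondecreasing in $\alpha$, because moments are log-convex and $q\ge2$. The second is strictly increasing. Thus $e_j=1-c_{j+1}/c_j$ is a nondecreasing sequence in $(0,1)$, strictly increasing if $q=\infty$.

Let $J$ be a random integer whose law is proportional to $c_j\lambda^j/j!$. Differentiating the series, we get
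\[
\partial_\lambda\phi=\mathbb E\,e_J\in[e_0,1],\qquad\lambda\,\partial_\lambda^2\phi=\operatorname{Cov}(J,e_J)\ge0,
\]
and the covariance is positive if $q=\infty$. It remains to note that $\phi'/\sigma=\partial_\lambda\phi/2\tau$ and $\phi''-\phi'/\sigma=\lambda\,\partial_\lambda^2\phi/\tau$.
\end{proof}

Extended evenly in $\sigma$, the function $\phi(\cdot,\tau)$ is smooth and uniformly convex. Hence its Legendre transform
\[
\Phi(v,\tau)=\sup_\sigma\big(\sigma v-\phi(\sigma,\tau)\big)
\]
is smooth on $\mathbb R\times(0,\infty)$ and even in $v$. The same holds for
\[
a=\frac{\partial_v\Phi}v,\qquad b=\partial_v^2\Phi,
\]
so all three are smooth functions of $(v^2,\tau)$. We also set
\[
\Phi_0(v)=\frac{(rv)^p}p-\log(Z_qr^n),\qquad\delta(\tau)=-\log\int_{\mathbb R^n}e^{-\frac{|y|^2}{4\tau}}h_0\,dy,\qquad\bar\delta(T)=\frac1T\int_0^T\delta\,d\tau.
\]

\begin{lemma}\label{lem:Phi}
The following hold for $v\ge0$ and $\tau>0$.
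\begin{enumerate}[(1)]
\item $0<b\le a$ and $v\,\partial_va=b-a$. If $p=1$ and $v>0$, then $b<a$.
\item $\partial_\tau\Phi=v^2-\frac{n-1}a-\frac1b$.
\item $\tau v^2-\frac n2\log(4\pi\tau)-\delta(\tau)\le\Phi(v,\tau)\le\Phi_0(v)+\tau v^2$.
\item $\bar\delta(T)\to0$ as $T\to\infty$. If $p=1$, then $\bar\delta(T)\le r\sqrt{n/T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the point $\sigma$ where $\phi'=v$ we have $a=\sigma/\phi'$, $b=1/\phi''$ and $\partial_\tau\Phi=-\partial_\tau\phi$. So (1) follows from Lemma \ref{lem:model}, and (2) is the heat equation $\partial_\tau\phi=\phi''+\frac{n-1}\sigma\phi'-(\phi')^2$.

By Lemma \ref{lem:model}, $\phi\le\phi(0,\tau)+\sigma^2/4\tau$, and $\phi(0,\tau)=\frac n2\log(4\pi\tau)+\delta(\tau)$. This gives the lower bound in (3). If $\xi\in\mathbb R^n$ has length $v$, Young's inequality gives $h_0(y)\le e^{\Phi_0(v)-\xi\cdot y}$. Convolving with the heat kernel, we get $h(y,\tau)\le e^{\Phi_0(v)+\tau v^2-\xi\cdot y}$, which is the upper bound.

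We have $\delta\to0$ as $\tau\to\infty$ and $\delta=O(|\log\tau|)$ as $\tau\to0$, so $\bar\delta(T)\to0$. Let $p=1$ and $z=r/(2\sqrt{n\tau})$. Restricting the integral defining $\delta$ to the ball of radius $\theta r$, $\theta\le1$, gives $\delta\le n(\theta^2z^2-\log\theta)$. The choice $\theta=\min(1,1/z)$ yields $\delta\le nz=\frac r2\sqrt{n/\tau}$. Averaging proves (4).
\end{proof}

Let $\rho_0$ be tame and let $K$ be a constant with $\inf_{M\times[0,T]}(R+K)>0$. Put
\[
v=\sqrt{|\nabla f|^2+R+K},\qquad X=\frac{\nabla f}v,\qquad
\E(\tau)=\int_M\big(\Phi(v,\tau)+f\big)\rho\,dg-n-K\tau.
\]
Below, $a$ and $b$ are evaluated at $(v,\tau)$.

\begin{proposition}\label{prop:mono}
For $\tau>0$ we have $\E'(\tau)=-\int_M\D\rho\,dg\le0$, where
\begin{equation}\label{eq:D}
\begin{split}
\D={}&\frac1a\big|a\,Ric+\nabla(a\nabla f)-g\big|^2\\
&+\Big(\frac1b-\frac1a\Big)\Big(|X-b\nabla v|^2+\frac{R+K}{v^2}\big(1+b(a-b)|\nabla v|^2\big)\Big).
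\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Since $v^2=Q+K$, we have $D\big(\Phi(v,\tau)\big)=\frac a2DQ+\partial_\tau\Phi$. By Lemma \ref{lem:DQ} and integration by parts,
\[
\int_M\frac a2(DQ)\rho\,dg=\int_M\Big(-a|P|^2+v\langle\nabla a,\nabla v\rangle-2P(\nabla a,\nabla f)\Big)\rho\,dg.
\]
By Lemma \ref{lem:Phi}(2) and \eqref{eq:shannon},
\[
\int_M(\partial_\tau\Phi+Df)\rho\,dg-K=\int_M\Big(2\tr P-\frac{n-1}a-\frac1b\Big)\rho\,dg.
\]
Therefore $-\E'$ is the integral against $\rho\,dg$ of
\begin{equation}\label{eq:integrand}
a|P|^2+2P(\nabla a,\nabla f)-2\tr P+\frac{n-1}a+\frac1b-v\langle\nabla a,\nabla v\rangle.
\end{equation}
The tensor in the first term of \eqref{eq:D} is $aP+\nabla a\otimes\nabla f-g$. Subtracting that first term from \eqref{eq:integrand} leaves
\[
\frac1b-\frac1a+\frac2a\langle\nabla a,\nabla f\rangle-\frac1a|\nabla a|^2|\nabla f|^2-v\langle\nabla a,\nabla v\rangle.
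\]
As $v\nabla a=-(a-b)\nabla v$, this equals $\frac1b-\frac1a$ times
\begin{align*}
&1-2b\langle X,\nabla v\rangle-b(a-b)|X|^2|\nabla v|^2+ab|\nabla v|^2\\
&\qquad=|X-b\nabla v|^2+(1-|X|^2)\big(1+b(a-b)|\nabla v|^2\big).
\end{align*}
Finally $1-|X|^2=(R+K)/v^2$. Every term in \eqref{eq:D} is nonnegative by Lemma \ref{lem:Phi}(1).
\end{proof}

\textbf{Remark.} For $p=2$ one has $a=b=2\tau+r^2$, and Proposition \ref{prop:mono} is Perelman's formula. For every $p$, the expression $\D$ vanishes on $\mathbb R^n$ when $K=0$ and $\rho=h$. This is why no constant is lost.

\section{Comparison with the Nash entropy}

For a smooth probability density $u$ on $(M,g(0))$, either tame or compactly supported, define
\begin{align*}
I_p(u)&=\int_{\{u>0\}}\big(|\nabla\log u|^2+R+K\big)^{\frac p2}u\,dg,\\
\E_0(u)&=\frac{r^p}pI_p(u)-\int_Mu\log u\,dg-\log(Z_qr^n)-n.
\end{align*}
For tame $\rho_0$, with evolution $\rho=e^{-f}$, let
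\[
\N_{\rho_0}(\tau)=\int_Mf\rho\,dg-\frac n2\log(4\pi\tau)-\frac n2.
\]
We shall use Gibbs' inequality: $-\int\rho_2\log\rho_1\ge-\int\rho_2\log\rho_2$ for probability densities $\rho_1,\rho_2$.

\begin{proposition}\label{prop:tame}
If $\rho_0$ is tame and $\inf(R+K)>0$, then
\begin{equation}\label{eq:tame}
\E_0(\rho_0)\ge\N_{\rho_0}(T)-\bar\delta(T)+\int_0^T\Big(1-\frac\tau T\Big)\int_M\D\rho\,dg\,d\tau.
\end{equation}
On an ancient solution with $\bar W>-\infty$, for every $K>0$,
\begin{equation}\label{eq:ancient}
\E_0(\rho_0)\ge\bar W+\int_0^\infty\!\!\int_M\D\rho\,dg\,d\tau.
\end{equation}
\end{proposition}

\begin{proof}
The upper bound in Lemma \ref{lem:Phi}(3) and dominated convergence give $\limsup_{\tau\to0}\E(\tau)\le\E_0(\rho_0)$. The lower bound and \eqref{eq:shannon} give
\[
\E(\tau)+\delta(\tau)\ge\int_M(\tau Q+f)\rho\,dg-\frac n2\log(4\pi\tau)-n=\frac d{d\tau}\big(\tau\N_{\rho_0}(\tau)\big).
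\]
Hence, by Proposition \ref{prop:mono},
\[
\E_0(\rho_0)\ge\frac d{d\tau}\big(\tau\N_{\rho_0}(\tau)\big)-\delta(\tau)+\int_0^\tau\!\!\int_M\D\rho\,dg\,d\tau'.
\]
Averaging over $\tau\in(0,T)$ proves \eqref{eq:tame}.

By \eqref{eq:rep} and Fubini's theorem, at $\tau=T$,
\begin{equation}\label{eq:fubini}
\int_Mf\rho\,dg=\int_M\rho_0(x)\bigg(\int_Mf(z,T)H_{(z,-T)}(x,0)\,dg_{-T}(z)\bigg)dg_0(x).
\end{equation}
By Gibbs' inequality the inner integral is at least $\N_{(x,0)}(T)+\frac n2\log(4\pi T)+\frac n2$. On an ancient solution it follows that $\N_{\rho_0}(T)\ge\bar W$. Letting $T\to\infty$ in \eqref{eq:tame} gives \eqref{eq:ancient}.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $(M,g(t))_{t\in[-T,0]}$ be a Ricci flow with $R\ge-K$. Let $u\in C_0^\infty(M)$ be a probability density such that $\N_{(x,0)}(T)\ge-\beta$ on its support. Then, for all $r>0$ and $p\in[1,2]$,
\[
\E_0(u)\ge-\beta-\bar\delta(T).
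\]
In particular, on an ancient solution $\E_0(u)\ge\bar W$, with $K=0$.
\end{proposition}

\begin{proof}
We may assume $I_p(u)<\infty$. It is enough to prove the inequality for each smaller $T$ and each larger $K$, since the hypothesis persists by Lemma \ref{lem:facts}(1). So we may assume that Proposition \ref{prop:tame} applies.

For $0<\varepsilon<1$ the density $\rho_0=(1-\varepsilon)u+\varepsilon\rho_*$ is tame. The integrand of $I_p$ is convex and homogeneous of degree one in $(u,\nabla u)$, and $-s\log s$ is subadditive. Therefore
\begin{equation}\label{eq:mix}
\E_0(\rho_0)\le(1-\varepsilon)\E_0(u)+\varepsilon\E_0(\rho_*)-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon).
\end{equation}
Split $\rho_0$ into its two summands in \eqref{eq:fubini}. For the first, apply Gibbs' inequality to each heat kernel. For the second, apply it to the evolution of $\rho_*$. This gives
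\[
\N_{\rho_0}(T)\ge-(1-\varepsilon)\beta+\varepsilon\N_{\rho_*}(T).
\]
Both $\E_0(\rho_*)$ and $\N_{\rho_*}(T)$ are finite, so the claim follows from \eqref{eq:tame} as $\varepsilon\to0$. For an ancient solution, let $T\to\infty$.
\end{proof}

\section{Proof of the isoperimetric, noncollapsing and Sobolev theorems}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $p=1$ and define $r$ by $\omega_nr^n=e^\beta\Vol(\Omega)$. Choose uniformly bounded probability densities $u_j\in C_0^\infty(\Omega)$ converging pointwise to $1_\Omega/\Vol(\Omega)$, with $\int|\nabla u_j|\,dg\to\Area(\partial\Omega)/\Vol(\Omega)$. Since $I_1(u_j)\le\int\big(|\nabla u_j|+\sqrt{R+K}\,u_j\big)dg$, we have
\begin{equation}\label{eq:limsup}
\limsup_{j\to\infty}\E_0(u_j)\le\frac r{\Vol(\Omega)}\Big(\Area(\partial\Omega)+\int_\Omega\sqrt{R+K}\,dg\Big)-\beta-n.
\end{equation}
On the other hand $\E_0(u_j)\ge-\beta-r\sqrt{n/T}$, by Proposition \ref{prop:compact} and Lemma \ref{lem:Phi}(4). So the left side of \eqref{eq:local} is at least $n\Vol(\Omega)/r$, which is its right side.
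\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Translate the given time to $0$. Theorem \ref{thm:local} with $K=0$, $\beta=-\bar W$ and $T\to\infty$ gives \eqref{eq:iso}. Euclidean balls give equality.

Conversely, suppose equality holds for $\Omega$. Take $p=1$, and $r$ and $u_j$ as above. Let $\rho_j=e^{-f_j}$ be the evolution of $(1-\frac1j)u_j+\frac1j\rho_*$, and let $\D_j$ be the quantity \eqref{eq:D} for $\rho_j$ with $K=1/j$. Changing $K$ from $0$ to $1/j$ increases $\E_0$ by at most $r/\sqrt j$. So \eqref{eq:mix}, \eqref{eq:limsup} and the assumed equality give $\limsup_j\E_0(\rho_j(\cdot,0))\le\bar W$. By \eqref{eq:ancient},
\begin{equation}\label{eq:zero}
\int_0^\infty\!\!\int_M\D_j\rho_j\,dg\,d\tau\longrightarrow0.
\end{equation}
Let $\rho=e^{-f}>0$ be the evolution of $1_\Omega/\Vol(\Omega)$. Then $\rho_j\to\rho$ in $L^1$, uniformly in $\tau$. By interior estimates the convergence is locally smooth for $\tau>0$.

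Suppose $R>0$ at a point with $\tau>0$. Nearby, $v=\sqrt{|\nabla f|^2+R}$ is positive, and
\[
\liminf_j\D_j\ge\Big(\frac1b-\frac1a\Big)\frac R{v^2}>0
\]
by Lemma \ref{lem:Phi}(1). This contradicts \eqref{eq:zero}. Hence $R\equiv0$ for $\tau>0$, and the evolution equation of $R$ gives $Ric\equiv0$.

Because $a$ is smooth in $(v^2,\tau)$, the first term of $\D_j$ also converges locally uniformly. So the smooth vector field $Y=a\nabla f$ satisfies $\nabla Y=g$. Then $\frac12|Y|^2$ has gradient $Y$ and Hessian $g$, and a complete manifold carrying such a function is Euclidean \cite{Tas}. The flow is thus the static Euclidean space up to the given time, and afterwards by uniqueness \cite{CZ}. In particular $\bar W=0$, and $\Omega$ is a ball by the equality case of the classical isoperimetric inequality.
\end{proof}

Suppose that on some slice the left side of \eqref{eq:iso} is always at least $c\Vol(\Omega)^{\frac{n-1}n}$. Apply this to the sets $\{|u|>s\}$, and use the coarea formula and Minkowski's inequality. We obtain
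\begin{equation}\label{eq:L1}
\int_M\big(|\nabla u|+\sqrt R\,|u|\big)dg\ge c\,\|u\|_{\frac n{n-1}}
\end{equation}
for $u\in C_0^\infty(M)$, and then for all $u\in W^{1,1}(M)$ by density. By Theorem \ref{thm:iso}, \eqref{eq:L1} holds with $c=n(\omega_ne^{\bar W})^{1/n}$.

\begin{proof}[Proof of Corollary \ref{cor:vol}]
(a) Let $V(s)=\Vol(B_t(x,s))$. Applying \eqref{eq:L1} to Lipschitz functions of the distance from $x$ gives
\[
V'+\sqrt A\,V\ge n\big(\omega_ne^{\bar W}\big)^{\frac1n}V^{\frac{n-1}n}\qquad\text{for almost every }s\in(0,r).
\]
This is a linear differential inequality for $V^{1/n}$. Integrating it and using Jensen's inequality,
\[
V(r)^{\frac1n}\ge\big(\omega_ne^{\bar W}\big)^{\frac1n}\int_0^re^{-s\sqrt A/n}ds\ge\big(\omega_ne^{\bar W}\big)^{\frac1n}\,r\,e^{-r\sqrt A/2n}.
\]

(b) One direction is Theorem \ref{thm:iso}. For the other, apply \eqref{eq:L1} to a conjugate heat kernel $H$ at backward time $\tau$. The inequality $\W\le\N$ says that $\int(|\nabla\log H|^2+R)H\,dg\le n/2\tau$. So the left side of \eqref{eq:L1} is at most $\sqrt{n/\tau}$. By Jensen's inequality the right side is at least $c\exp\big(\frac1n\int H\log H\,dg\big)$. Hence $\N(\tau)\ge n\log c-\frac n2\log(4\pi en)$ for all $\tau$.
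\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
(a) Suppose first that $|u|^p$ is smooth. With $K=0$,
\[
I:=I_p(|u|^p)=p^p\int_M\big(|\nabla u|^2+p^{-2}Ru^2\big)^{\frac p2}dg.
\]
Proposition \ref{prop:compact} gives $\E_0(|u|^p)\ge\bar W$ for every $r$. This forces $I>0$, and the choice $r^p=n/I$ yields
\begin{equation}\label{eq:lsi2}
\int_M|u|^p\log|u|^p\,dg\le\frac np\log\frac In-\frac nq-\log Z_q-\bar W,
\end{equation}
which is \eqref{eq:lsi}. For general $u$, the functions $|u|e^{-\varepsilon/u^2}$ have smooth $p$-th powers and converge to $|u|$ in $W^{1,p}$, so we normalize them and pass to the limit. By density and the local Sobolev embedding, \eqref{eq:lsi} extends to all compactly supported $u\in W^{1,p}$.

\medskip
(b) For $p=1$ this is \eqref{eq:L1}. Let $p>1$. We test \eqref{eq:lsi} on a one-parameter family of functions of a minimizer. This is in the spirit of \cite{BCL}, where functions of the distance are used. We then finish with a one-dimensional version of the transport argument of \cite{CNV}.

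\emph{Step 1: a minimizer.} Put $V=p^{-p}R^{p/2}$. If \eqref{eq:sob} fails, there is a bounded smooth domain $U$ (equal to $M$ if $M$ is closed) with
\begin{equation}\label{eq:contra}
\Lambda:=\inf\Big\{\int_U\big(|\nabla u|^p+V|u|^p\big)dg:\ u\in W_0^{1,p}(U),\ \|u\|_{p^*}=1\Big\}<e^{\frac pn\bar W}S_{n,p}\le S_{n,p}.
\end{equation}
Let $u\ge0$ be a weak limit of a nonnegative minimizing sequence $u_j$. By Lions' lemma \cite[Lemma I.1]{Li}, applied in almost Euclidean charts, we have along a subsequence
\[
u_j^{p^*}dg\rightharpoonup u^{p^*}dg+\sum_{i\ge1}\nu_i\delta_{x_i},\qquad\lim_j|\nabla u_j|^pdg\ge|\nabla u|^pdg+S_{n,p}\sum_{i\ge1}\nu_i^{p/p^*}\delta_{x_i}.
\]
With $\nu_0=\int u^{p^*}dg$ we have $\sum_{i\ge0}\nu_i=1$ and $\Lambda\ge\Lambda\nu_0^{p/p^*}+S_{n,p}\sum_{i\ge1}\nu_i^{p/p^*}$. Since $\Lambda<S_{n,p}$, there are no atoms. Thus $u$ is a minimizer, and weakly in $U$
\begin{equation}\label{eq:EL}
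-\dv\big(|\nabla u|^{p-2}\nabla u\big)+Vu^{p-1}=\Lambda u^{p^*-1}.
\end{equation}

\emph{Step 2: a differential inequality.} Put $k=n/p>1$ and $m=n/q=n-k$. Define $w\in(0,\infty]$ by $u=w^{1-k}$, so that $u^{p^*}=w^{-n}$ and $u^{p^*-1}=w^{-m-1}$. For $s>0$ let
\[
y(s)=s^m\int_Ue^{-sw}dg,\qquad Y(s)=\int_s^\infty y(\sigma)\,d\sigma.
\]
The function $y$ is smooth and positive, and $Y\le\Gamma(m+1)\int u^{p^*-1}dg<\infty$. From $\int w^{-n}dg=1$ and Fubini's theorem,
\begin{equation}\label{eq:moments}
\int_0^\infty s^{k-1}y\,ds=\Gamma(n),\qquad\int_0^\infty s^ky'\,ds=m\Gamma(n)-\Gamma(n+1)=-k\Gamma(n),
\end{equation}
both integrals being absolutely convergent.

Fix $s$, and consider the functions of $u$ given by
\[
G(u)=e^{-sw/p},\qquad\Xi(u)=\int_0^u(G')^p=\frac{k-1}{(n-p)^p}\,s^{p-m-1}w^{m+1}\int_s^\infty\sigma^me^{-\sigma w}d\sigma.
\]
Here we used $G'(u)=\frac s{n-p}w^ke^{-sw/p}$. Both functions are $C^1$ and Lipschitz on $[0,\infty)$, and both vanish at $0$. By H\"older's inequality, $G^p\le u^{p-1}\Xi$. Using $p\le2$ and testing \eqref{eq:EL} with $\Xi(u)$, we find
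\begin{align*}
\int_U\big(|\nabla G(u)|^2+p^{-2}R\,G(u)^2\big)^{\frac p2}dg&\le\int_U\big(\Xi'(u)|\nabla u|^p+Vu^{p-1}\Xi(u)\big)dg\\
&=\Lambda\,\frac{k-1}{(n-p)^p}\,s^{p-m-1}Y(s).
\end{align*}
Apply \eqref{eq:lsi} to $G(u)/\|G(u)\|_p$, where $\|G(u)\|_p^p=s^{-m}y$. The left side of \eqref{eq:lsi} is $sy'/y-m-\log y+m\log s$. Since $k(p-1)=m$, the terms in $\log s$ cancel. We conclude that $\Lambda>0$ and
\begin{equation}\label{eq:ode}
\bar W-m+\frac{sy'}y\le k\log(C\Lambda)+\log y+k\log\frac Yy,\qquad C=\frac{L_{n,p}}{p(n-p)^{p-1}}.
\end{equation}

\emph{Step 3: integration.} By \eqref{eq:moments}, $d\pi=s^{k-1}y\,ds/\Gamma(n)$ is a probability measure. Let $\theta$ be the increasing diffeomorphism of $(0,\infty)$ with
\[
\frac{s^{k-1}y}{\Gamma(n)}=\frac{\theta^{k-1}e^{-\theta}\theta'}{\Gamma(k)}.
\]
Using $\log x\le x-1$,
\begin{align*}
\log y+k\log\frac Yy&=\log\frac{\Gamma(n)}{\Gamma(k)}+(k-1)\log\frac{\theta Y}{sy}+\log\frac{\theta'Y}y-\theta\\
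&\le\log\frac{\Gamma(n)}{\Gamma(k)}-k+\frac{Y\,(s^{k-1}\theta)'}{s^{k-1}y}-\theta.
\end{align*}
By Tonelli's theorem, $\int_0^\infty Y(s^{k-1}\theta)'ds=\int_0^\infty s^{k-1}\theta y\,ds=k\Gamma(n)$. So the last two terms cancel on integration against $\pi$. Insert this bound in \eqref{eq:ode}, integrate against $\pi$, and use \eqref{eq:moments}. The result is
\[
\bar W-m\le k\log(C\Lambda)+\log\frac{\Gamma(n)}{\Gamma(k)},
\]
that is,
\[
\Lambda\ge e^{\frac pn\bar W}\,\frac{e^{1-p}}C\Big(\frac{\Gamma(k)}{\Gamma(n)}\Big)^{\frac pn}=e^{\frac pn\bar W}S_{n,p}.
\]
This contradicts \eqref{eq:contra} and proves (b).

\medskip
It remains to show that \eqref{eq:lsi} fails for $p>2$. Take the slice of the shrinking sphere with $Ric=\frac12g$. Then $R=\frac n2$ and $\bar W=\log\Vol(M)-\frac n2\log(4\pi e)$. For constant $u$ and $m=n/q$, the equivalent form \eqref{eq:lsi2} reads
\[
\log(\omega_nn^n)+m-m\log m+\log\Gamma(1+m)\le\frac n2\log(2\pi en).
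\]
Equality holds at $m=n/2$. The derivative of the left side in $m$ is $(\log\Gamma)'(1+m)-\log m$, which is positive by strict convexity of $\log\Gamma$. So the inequality is false for $m>n/2$, that is, for $p>2$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Sharp geometric inequalities for closed hypersurfaces in manifolds with nonnegative Ricci curvature}, Invent. Math. 222 (2020).
\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976).
\bibitem{BCL} D. Bakry, D. Concordet and M. Ledoux, \emph{Optimal heat kernel bounds under logarithmic Sobolev inequalities}, ESAIM Probab. Statist. 1 (1997).
\bibitem{BK} Z. Balogh and A. Krist\'aly, \emph{Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature}, Math. Ann. 385 (2023).
\bibitem{BKT} Z. Balogh, A. Krist\'aly and F. Tripaldi, \emph{Sharp log-Sobolev inequalities in $CD(0,N)$ spaces with applications}, J. Funct. Anal. 286 (2024).
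\bibitem{Bam} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{BC} F. Barthe and D. Cordero-Erausquin, \emph{Inverse Brascamp--Lieb inequalities along the heat equation}, Lecture Notes in Math. 1850, Springer, 2004.
\bibitem{Br} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{A uniform Sobolev inequality for ancient Ricci flows with bounded Nash entropy}, arXiv:2107.01419.
\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret and C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. 182 (2004).
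\bibitem{DD} M. Del Pino and J. Dolbeault, \emph{The optimal Euclidean $L^p$-Sobolev logarithmic inequality}, J. Funct. Anal. 197 (2003).
\bibitem{Gen} I. Gentil, \emph{The general optimal $L^p$-Euclidean logarithmic Sobolev inequality by Hamilton--Jacobi equations}, J. Funct. Anal. 202 (2003).
\bibitem{Ham} R. Hamilton, \emph{An isoperimetric estimate for the Ricci flow on the two-sphere}, Ann. of Math. Stud. 137, 1995.
\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{Hsu} S.-Y. Hsu, \emph{Uniform Sobolev inequalities for manifolds evolving by Ricci flow}, arXiv:0708.0893.
\bibitem{Ko} R. Koirala, \emph{Sharp Gaussian isoperimetry along a Ricci flow}, arXiv:2605.21193.
\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoamericana 1 (1985).
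\bibitem{MZ} Z. Ma and Y. Zhang, \emph{Perelman's entropy on ancient Ricci flows}, arXiv:2101.01233.
\bibitem{MS} J. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, and \emph{Addenda}, J. Geom. Anal. 14 (2004).
\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976).
\bibitem{Tas} Y. Tashiro, \emph{Complete Riemannian manifolds and some vector fields}, Trans. Amer. Math. Soc. 117 (1965).
\bibitem{TZ} G. Tian and Q. S. Zhang, \emph{Isoperimetric inequality under K\"ahler Ricci flow}, arXiv:1203.1400.
\bibitem{Ye} R. Ye, \emph{The logarithmic Sobolev inequality along the Ricci flow}, arXiv:0707.2424.
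\bibitem{QZ} Q. S. Zhang, \emph{A uniform Sobolev inequality under Ricci flow}, arXiv:0706.1594.
\bibitem{Zhang} Y. Zhang, \emph{Entropy, noncollapsing, and a gap theorem for ancient solutions to the Ricci flow}, Comm. Anal. Geom. 29 (2021); arXiv:1702.05118.
\end{thebibliography}

\end{document}
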